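\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[british]{babel}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{chernoff}{Chernoff bounds}

\theoremstyle{definition}
\newtheorem*{alg}{Algorithm}
\newtheorem*{update}{Update at a vertex}

\numberwithin{equation}{section}

\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Ind}{\mathcal{I}}
\newcommand{\Good}{\mathcal{E}}
\newcommand{\Field}{\mathbb{F}}
\newcommand{\Bin}{\mathrm{Bin}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{On-line colouring of an unknown graph in random order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The vertices of an unknown graph $G$ arrive in a uniformly random order, and each must be coloured when it arrives. We show that this can be done with $O(\chi \log(2\chi) \log^3 n)$ colours in expectation, where $n$ and $\chi$ are the order and chromatic number of $G$, and that every algorithm needs $\Omega(\chi \log n)$ colours on some graph. The best competitive ratio is therefore $(\log n)^{\Theta(1)}$, whereas in adversarial order it is $n^{1-o(1)}$. The algorithm applies equally to hypergraphs and to chain partitions of posets. For hypergraphs we raise the lower bound on the ratio to $(\log n)^{2-o(1)}$.
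\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

Graph colouring is among the oldest problems in the theory of on-line algorithms. The $n$ vertices of a graph $G$ are shown one at a time, each with its edges to the earlier vertices. A vertex must be given a colour at once, this colour can never be changed, and adjacent vertices must have different colours. A randomized algorithm has \emph{competitive ratio} $R(n)$ if it uses at most $R(n)\chi(G)$ colours in expectation on every graph $G$ of order $n$.

When an adversary chooses the order, very little can be achieved. Lov\'asz, Saks and Trotter~\cite{LST} found the first algorithm with ratio $o(n)$. Vishwanathan~\cite{Vis} obtained the ratio $O(n/\sqrt{\log n})$ by using randomness, and showed that for each fixed $k$ every algorithm needs $\Omega(\log^{k-1} n)$ colours on some $k$-colourable graph. Halld\'orsson~\cite{Hal} reduced the ratio to $O(n/\log n)$. This is nearly optimal, since Halld\'orsson and Szegedy~\cite{HS} proved a lower bound of $\Omega(n/\log^2 n)$.

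The usual way to weaken the adversary is to let it choose the graph but to present the vertices in a uniformly random order. Work on this model has centred on First-Fit, the algorithm that always uses the least available colour. Ku\v{c}era~\cite{Kuc} showed that its ratio is still $n^{1-o(1)}$. Frei et al.~\cite{Frei} and Bosek, Gutowski, Laso\'n and Przyby{\l}o~\cite{BGLP} showed that on the worst forests it uses $\Theta(\log n/\log\log n)$ colours, slightly fewer than in adversarial order. These results leave open the basic question about the model: does a random order allow \emph{some} algorithm to colour every graph well? We know of no earlier upper bound on the ratio better than the bound $O(n/\log n)$ inherited from the adversarial model.

The secretary problem gives grounds for hope. Suppose that the elements of an unknown poset arrive in random order and that we wish to stop at a maximal one. Garrod and Morris~\cite{GM}, building on work of Preater~\cite{Pre}, showed that this can be done with probability at least $\frac1e$ given only the number of elements and the number of maximal elements, and Freij and W\"astlund~\cite{FW} dispensed with the latter. Babaioff, Immorlica and Kleinberg~\cite{BIK} and Rubinstein~\cite{Rub} studied the selection of one heavy member of an arbitrary downward-closed family. Here the best ratio is $\Theta(\log n)$, by recent results of Rubinstein and Singla~\cite{RS} and Zhang~\cite{Zha}. However, we cannot colour a graph simply by selecting independent sets one after another, because the vertices rejected by one selection algorithm need not reach the next in a random order. Nor can we use the algorithm of Gupta, Kehne and Levin~\cite{GKL} for set cover in random order. Its ratio is $O(\log(mn))$ for a given collection of $m$ sets, and our sets are unknown and may be exponentially many.

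In this paper we answer the question by showing that the best ratio is polylogarithmic. Our results for graphs are the following two theorems.

\begin{theorem} \label{thm:upper}
There are a constant $C$ and a randomized on-line algorithm with the following property. If the vertices of a graph of order $n \geq 2$ and chromatic number $\chi$ arrive in a uniformly random order, then the expected number of colours used is at most
\begin{equation} \label{eqn:bound}
C \chi \log(2\chi) \log^3 n.
\end{equation}
In particular, the competitive ratio is $O(\log^4 n)$.
\end{theorem}

\begin{theorem} \label{thm:lower}
Every randomized on-line algorithm for colouring graphs in random order has competitive ratio $\Omega(\log n)$, even if it is told $n$.
\end{theorem}

The algorithm in Theorem~\ref{thm:upper} is told neither $n$ nor $\chi$. For each fixed $k$ it uses $O(\log^3 n)$ colours on $k$-colourable graphs, which for $k \geq 5$ is impossible in adversarial order by Vishwanathan's bound. It does not run in polynomial time, and this is to be expected. An off-line algorithm can shuffle the vertices itself, and approximating $\chi$ within a factor of $n^{1-\epsilon}$ is NP-hard~\cite{Zuc}.

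The proof uses almost nothing about graphs. Let us call $(V,\Ind)$ a \emph{system} if $\Ind$ is a family of subsets of the finite set $V$ that contains all singletons and is closed under taking subsets. We wish to partition $V$ into members of $\Ind$, and we write $\chi$ for the least possible number of parts. This is the problem of colouring a hypergraph with no monochromatic edge, and it includes bin packing in any number of dimensions.

\begin{theorem} \label{thm:systems}
Theorem~\ref{thm:upper} holds for all systems, with the same bound~\eqref{eqn:bound}. On the other hand, every randomized on-line algorithm for colouring systems in random order, even one that is told $n$, has competitive ratio
\[
\Omega\left( \frac{\log^2 n}{(\log\log n)^3} \right).
\]
\end{theorem}

Partitioning is thus strictly harder than selection. The chains of a poset form a system, for which $\chi$ is the width of the poset by Dilworth's theorem~\cite{Dil}, so we also obtain the following.

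\begin{corollary}
If the $n \geq 2$ elements of an unknown poset of width $w$ arrive in random order, then they can be partitioned on-line into $O(w \log(2w) \log^3 n)$ chains in expectation.
\end{corollary}

For comparison, Bosek and Krawczyk~\cite{BK} achieve $w^{O(\log\log w)}$ chains in adversarial order, with no dependence on $n$.

We have not determined the exact power of $\log n$, either for graphs or for systems. We suspect that for systems the lower bound is nearer the truth.

\begin{conjecture}
There is an on-line algorithm for colouring systems in random order with competitive ratio $O(\log^2 n)$.
\end{conjecture}

Our starting point is the device on which the algorithm of Garrod and Morris rests: if a \emph{binomial} number of initial arrivals are set aside, then each element lies in this sample independently~\cite[Lemma~3.1]{GM}. We colour such a sample off-line and then move vertices into and out of it, one at a time, without disturbing its distribution. Reversible updates of a sample, and the interleaving of old and new elements that they require, are taken from Singla's proof of the matroid secretary conjecture~\cite{Sin}. There it is enough to accept an optimal element with constant probability, whereas we must colour all but a handful of the vertices. Our main task is therefore to find a random colouring that uses few colours and into which any given vertex can almost always be inserted. We obtain one by repeatedly removing a set drawn from the hard-core model, a familiar tool in off-line colouring (see~\cite{MR}). The estimate that makes this work, Lemma~\ref{lem:insert}, is akin to the analysis of differentially private set cover by Gupta, Ligett, McSherry, Roth and Talwar~\cite{GLMRT}.

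The rest of the paper has three sections. Section~\ref{sec:formal} sets up the model. In Section~\ref{sec:upper} we shall construct the algorithm and prove the bound~\eqref{eqn:bound} for all systems, and in Section~\ref{sec:lower} we shall prove the two lower bounds.

\section{Formal model and notation} \label{sec:formal}

Let $(V,\Ind)$ be a system with $|V| = n$. We call the elements of $V$ \emph{vertices} and the members of $\Ind$ \emph{independent sets}; a graph gives a system in the obvious way. A \emph{colouring} of $S \subseteq V$ is a map $c : S \to \{1,2,\ldots\}$ with $c^{-1}(j) \in \Ind$ for every $j$. We write $\max c$ for its largest value, which we take to be $0$ if $S$ is empty. Observe that every $S \subseteq V$ has an independent subset of size at least $|S|/\chi$.

The order of arrival is a uniformly random bijection $\pi : [n] \to V$, where $[n] = \{1,\ldots,n\}$. What has been seen at time $t$ is the family
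\[
\Ind_t = \{ I \subseteq [t] : \pi(I) \in \Ind \},
\]
which for a graph carries the same information as the subgraph induced by the first $t$ vertices. An \emph{on-line algorithm} assigns to $\pi(t)$ a colour, from some countable set, that depends only on $t$, on $\Ind_t$ and on random choices independent of $\pi$. Its colour classes must always be independent. We count the distinct colours that it uses, and we place no limit on its computation.

We write $S + v$ for $S \cup \{v\}$, and all logarithms are natural. We shall need the following standard estimates.

\begin{chernoff}
If $X \sim \Bin(N,p)$, $\mu = Np$ and $\epsilon > 0$, then
\[
\Prob(X \leq \mu/2) \leq e^{-\mu/8}, \quad \Prob(X \geq 2\mu) \leq e^{-\mu/3}, \quad \Prob(X \geq \mu + \epsilon N) \leq e^{-2\epsilon^2 N}.
\]
\end{chernoff}

\section{Upper bound} \label{sec:upper}

Fix a system $(V,\Ind)$. The algorithm will work in rounds, each with its own palette and each concerned with the first $t$ vertices for some $t \geq 2$. The parameters of such a round are
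\begin{equation} \label{eqn:parameters}
p = \frac67, \qquad m = \lceil 4 \log t \rceil \qquad \text{and} \qquad \lambda = \frac{1}{2m}.
\end{equation}
We regard $t$ as fixed until the algorithm has been stated.

We first describe how the sample will be coloured. For $S \subseteq V$, let
\[
Z(S) = \sum_{I \subseteq S,\ I \in \Ind} \lambda^{|I|}.
\]
The \emph{hard-core distribution} on $S$ gives each independent set $I \subseteq S$ probability $\lambda^{|I|}/Z(S)$. Set $S_1 = S$ and, for $j = 1,2,\ldots$, draw $I_j$ from the hard-core distribution on $S_j$, give its vertices colour $j$, and set $S_{j+1} = S_j \setminus I_j$. Since singletons are independent, the sets $S_j$ are almost surely empty from some point on, and so we obtain a random colouring of $S$. We denote its distribution by $P_S$. As $Z(\emptyset) = 1$, every colouring $c$ of $S$ has probability
\begin{equation} \label{eqn:law}
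P_S(c) = \frac{\lambda^{|S|}}{\prod_{j \geq 1} Z(S_j)}, \qquad \text{where } S_j = \{u \in S : c(u) \geq j\}.
\end{equation}

We need two properties of this distribution. The first is that it uses few colours. Let
\[
K(t) = 8 m \chi \log(4\chi) (\log t + 2).
\]

\begin{lemma} \label{lem:few}
If $|S| \leq t$ and $c$ has distribution $P_S$, then $\Exp(\max c) \leq K(t)$.
\end{lemma}

\begin{proof}
Let $I$ be drawn from the hard-core distribution on a set $R$ of size $s$. Counting only the subsets of a largest independent set in $R$, we have
\[
Z(R) \geq (1+\lambda)^{s/\chi} \geq e^{\lambda s/(2\chi)}.
\]
Hence, by Jensen's inequality,
\[
(4\chi)^{-\Exp|I|} \leq \Exp\big( (4\chi)^{-|I|} \big) \leq \frac{1}{Z(R)} \left( 1 + \frac{\lambda}{4\chi} \right)^{s} \leq e^{-\lambda s/(4\chi)}.
\]
Thus $\Exp|I| \geq \gamma s$, where $\gamma = \lambda/(4\chi \log(4\chi)) < 1$.

It follows that $\Exp|S_{j+1}| \leq t(1-\gamma)^j$ for all $j \geq 0$. Writing $J = \lceil \gamma^{-1} \log t \rceil$, we obtain
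\[
\Exp(\max c) = \sum_{j \geq 0} \Prob(S_{j+1} \neq \emptyset) \leq J + \sum_{j \geq J} t(1-\gamma)^j \leq J + \frac1\gamma \leq \frac{\log t + 2}{\gamma},
\]
and the last expression is $K(t)$.
\end{proof}

The second property concerns the insertion of a new vertex. Let $c$ be a colouring of $S$ and let $v \notin S$. We say that the colour $j$ is \emph{available} if $c^{-1}(j) + v \in \Ind$, and we then write $c_j$ for the colouring of $S+v$ that extends $c$ by giving $v$ colour $j$. Define
\[
w_j(S,c,v) =
\begin{cases}
P_{S+v}(c_j)/P_S(c) & \text{if $j$ is available}, \\
0 & \text{otherwise},
\end{cases}
\]
and let $W(S,c,v) = \sum_{j \geq 1} w_j(S,c,v)$. Thus $W$ is the factor by which the presence of $v$ changes the probability of seeing $c$ on $S$. The next lemma says that this factor is very rarely small, whatever $S$ and $v$ may be.

\begin{lemma} \label{lem:insert}
Let $S \subseteq V$ and $v \in V \setminus S$. Then $0 < W(S,c,v) < \infty$ for every colouring $c$ of $S$, and if $c$ has distribution $P_S$ then
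\[
\Prob\left( W(S,c,v) < \frac16 \right) \leq \frac1t.
\]
\end{lemma}

\begin{proof}
Let $A_j$ be the indicator of the event that $j$ is available, and let $a_j = \Exp(A_j \,|\, I_1,\ldots,I_{j-1})$. Each independent subset of $S_j + v$ that contains $v$ has the form $I + v$ with $I \subseteq S_j$ independent, so
\[
Z(S_j + v) = Z(S_j)(1 + \lambda a_j).
\]
Giving $v$ colour $j$ adds it to $S_1,\ldots,S_j$ and leaves the later sets unchanged. Therefore, by~\eqref{eqn:law},
\begin{equation} \label{eqn:wj}
w_j = \lambda A_j \prod_{i=1}^{j} \frac{1}{1 + \lambda a_i}.
\end{equation}
For $j > \max c$ we have $A_j = a_j = 1$. The $w_j$ are then positive and decrease geometrically, which proves the first assertion.

Now let $T$ be the least $j$ such that $A_1 + \ldots + A_j = m$, which is an almost surely finite stopping time. Since
\[
\Exp\big( 2^{-A_j} \,|\, I_1,\ldots,I_{j-1} \big) = 1 - \frac{a_j}{2} \leq e^{-a_j/2},
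\]
the products $\prod_{i \leq j} 2^{-A_i} e^{a_i/2}$ form a non-negative supermartingale starting at $1$. Stopping it at $T$ gives $\Exp\big( e^{(a_1 + \ldots + a_T)/2} \big) \leq 2^m$. By Markov's inequality and the choice of $m$,
\[
\Prob(a_1 + \ldots + a_T > 2m) \leq \left( \frac2e \right)^m \leq \frac1t.
\]
If $a_1 + \ldots + a_T \leq 2m$, then by~\eqref{eqn:wj} each of the first $m$ available colours has $w_j \geq \lambda e^{-2\lambda m} = \lambda/e$. In this case $W \geq \frac{1}{2e} > \frac16$.
\end{proof}

By a \emph{state} we mean a pair $(S,c)$, where $S \subseteq V$ and $c$ is a colouring of $S$. We shall change states only by the following operation, which affects a single vertex.

\begin{update}
Given a state $(S,c)$ and a vertex $v$, let $R = S \setminus \{v\}$, let $d$ be the restriction of $c$ to $R$, and write $w_j = w_j(R,d,v)$ and $W = W(R,d,v)$. If $W < \frac16$, do nothing. Otherwise,
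\begin{enumerate}[(i)]
\item if $v \notin S$, insert $v$, giving it colour $j$ with probability $w_j/W$;
\item if $v \in S$, delete $v$ with probability $1/(6W)$, and otherwise do nothing.
\end{enumerate}
We say that the update \emph{fails} if $v \notin S$ and $W < \frac16$.
\end{update}

The number $6$ here is $p/(1-p)$. In a binomial sample, these are the odds that a vertex is present given the status of all the others. This is what allows the deletions to balance the insertions exactly.

\begin{lemma} \label{lem:scan}
Let $B \subseteq V$, and let $u_1,\ldots,u_\tau$ be distinct vertices outside $B$, where $|B| + \tau \leq t$. Form $S$ by adding each $u_i$ to $B$ independently with probability $p$, and draw $c$ from $P_S$. Starting from $(S,c)$, update at $u_1,\ldots,u_\tau$ in turn. Then the expected number of updates that fail is at most $1$, and the expectation of the largest colour in the final state is at most $K(t)$.
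\end{lemma}

\begin{proof}
The initial state has distribution
\[
\nu(S,c) = p^{|S \setminus B|} (1-p)^{\tau - |S \setminus B|} P_S(c), \qquad B \subseteq S \subseteq B \cup \{u_1,\ldots,u_\tau\}.
\]
We claim that the update at $v = u_i$ preserves $\nu$. Its only moves are between a state $(R,d)$ with $v \notin R$ and $W = W(R,d,v) \geq \frac16$, and a state $(R+v,d_j)$ with $j$ available. By the definition of $w_j$, we have $\nu(R+v,d_j) = 6 w_j \, \nu(R,d)$, and so
\[
\nu(R,d) \cdot \frac{w_j}{W} = \nu(R+v,d_j) \cdot \frac{1}{6W}.
\]
The same mass therefore moves in each direction, which proves the claim.

Hence the state has distribution $\nu$ at every step. Under $\nu$ we have $|S| \leq t$, and the conditional distribution of $c$ given $S$ is $P_S$. By Lemma~\ref{lem:insert}, each of the $\tau \leq t$ updates fails with probability at most $1/t$. Lemma~\ref{lem:few} gives the bound for the final state.
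\end{proof}

We can now state the algorithm. Let $t_0 = 0$, and let $t_r = \lceil (8/7)^r \rceil$ for $r \geq 1$.

\begin{alg}
Round $r$ uses the parameters~\eqref{eqn:parameters} with $t = t_r$, and is responsible for the vertices that arrive at times $t_{r-1}+1,\ldots,t_r$.

Take $t$ slots, numbered $1,\ldots,t$, and for each of them toss a coin that shows heads with probability $p$. Let $X \sim \Bin(t,p)$ be the number of heads. Place $\pi(1),\ldots,\pi(X)$ in the head slots, in order, and place $\pi(X+1),\ldots,\pi(t)$ in the tail slots, in order, as they arrive. Start from the state $(S,c)$, where $S = \{\pi(1),\ldots,\pi(X)\}$ and $c$ is drawn from $P_S$. Go through the slots in order and update at the vertex in each, waiting for it to arrive if necessary.

A vertex for which the round is responsible receives the colour $(r,j)$ if it lies in a tail slot and its update inserts it with colour $j$. Otherwise it receives a \emph{private} colour, used for no other vertex.
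\end{alg}

This is an on-line algorithm. Round $r$ can be started at time $t_{r-1}+1$ by replaying the earlier arrivals. Its state only ever contains vertices that have arrived, and an update needs to know only the independent subsets of $S + v$. When a vertex arrives in a tail slot, all earlier slots are already filled, so its update can be made immediately. Finally, each vertex is updated at most once in a round, so an inserted vertex keeps its colour in all later states of that round. The vertices of colour $(r,j)$ therefore form an independent set.

To apply Lemma~\ref{lem:scan}, we must show that the sample is binomial even when the order of the updates is given. A little care is needed in the last round, where the vertices may run out before the slots do. Suppose that $X \leq n$. Let $\tau$ be the largest $i$ such that slots $1,\ldots,i$ are all eventually filled, let $u_1,\ldots,u_\tau$ be the vertices in these slots, and let $B$ be the set of vertices in later slots. Any filled slot after $\tau$ is a head slot, so the sample consists of $B$ and those $u_i$ whose coins show heads.

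\begin{lemma} \label{lem:independence}
Conditional on the event $X \leq n$ and on $\tau$, $u_1,\ldots,u_\tau$ and $B$, the first $\tau$ coins are independent and each shows heads with probability $p$.
\end{lemma}

\begin{proof}
If $t \leq n$, then always $X \leq n$ and $\tau = t$. If $t > n$, then the event that $X \leq n$ and $\tau = i$ says that slot $i+1$ is the $(t-n)$th tail slot from the end. In either case this event is determined by the coins after the $i$th. Condition on an outcome of those coins for which it holds. This determines the set of filled slots and leaves the distribution of the first $i$ coins unchanged.

For each outcome of the first $i$ coins, the filled slots receive the first $\min\{n,t\}$ arrivals according to a fixed bijection. The resulting map from the filled slots to $V$ is thus a uniformly random injection, whatever that outcome is. So this map, which determines $u_1,\ldots,u_i$ and $B$, is independent of the first $i$ coins.
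\end{proof}

It remains to add up the colours.

\begin{proof}[Proof of Theorem~\ref{thm:upper} and of the upper bound in Theorem~\ref{thm:systems}]
Consider round $r$, and write $t = t_r$. If $X > n$, then the round makes no updates. Otherwise, by Lemma~\ref{lem:independence}, we may apply Lemma~\ref{lem:scan} conditionally on $\tau$, $u_1,\ldots,u_\tau$ and $B$. Hence, in expectation, at most $K(t)$ colours of the form $(r,j)$ are used, and at most one private colour is caused by a failed update.

The other private colours go to vertices that lie in the sample although the round is responsible for them. There are at most $\max\{X - t_{r-1},0\}$ of these. Since $t_{r-1} \geq \frac78 t - 2$ and $\frac78 - p = \frac1{56}$, their expected number is at most
\[
2 + t \, \Prob\big( X \geq \tfrac78 t \big) \leq 2 + t e^{-2t/56^2} = O(1).
\]

Only the rounds with $t_{r-1} < n$ colour any vertices. There are $O(\log n)$ of them, and each has $t_r \leq 2n$. The expected total number of colours is therefore
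\[
O\big( K(2n) \log n \big) = O\big( \chi \log(2\chi) \log^3 n \big). \qedhere
\]
\end{proof}

\section{Lower bounds} \label{sec:lower}

Our two constructions have the same outline. There is a set of \emph{sites}, divided into levels $1,\ldots,L$, and each site carries a random \emph{mark}, independently of the others. A site of level $i$ is represented by $2^{L-i}$ interchangeable vertices, so the lower levels tend to appear first. To bring the number of vertices up to exactly $n$, we add vertices that may be included in any independent set. These do not change $\chi$, and we shall ignore them.

We generate the random order by giving each vertex an independent exponential arrival time of rate $1$. The first vertex of a site to arrive is called its \emph{leader}. The arrival times of the leaders are independent, and at level $i$ they are exponential of rate $2^{L-i}$. We shall bound the expected number of colours when the marks are random, and then fix the marks by averaging.

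We begin with graphs. The construction is a variant of the adversary of Halld\'orsson and Szegedy~\cite{HS}, in which each vertex displays a list of colours and conceals which of them is its own. We use lists of size two, so that few vertices can give away the secret by arriving early.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $n$ be large, let $L$ be the largest odd integer with $4^L \leq n$, and let $k = L+1$. Partition the edges of the complete graph on $[k]$ into perfect matchings $M_1,\ldots,M_L$. The sites of level $i$ are the pairs $\sigma \in M_i$, and the mark $x(\sigma)$ is a uniformly random element of $\sigma$. This requires $\frac k2 (2^L - 1) \leq n$ vertices.

Vertices of the same site are non-adjacent, and vertices of different sites of the same level are adjacent. If $\sigma$ has a lower level than $\sigma'$, then their vertices are adjacent if and only if $x(\sigma) \notin \sigma'$. Vertices whose sites have the same mark are non-adjacent, so $\chi \leq k$.

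The \emph{rivals} of $\sigma$ are the sites of higher level that intersect $\sigma$; there are two at each higher level. The mark of $\sigma$ affects only the edges between $\sigma$ and its rivals. Call $\sigma$ \emph{blind} if its leader arrives before the leaders of all its rivals. For a site of level $i$, this has probability
\[
\frac{2^{L-i}}{2^{L-i} + 2(2^{L-i} - 1)} > \frac13,
\]
so the expected number of blind sites is at least $kL/6$.

Condition on the arrival times, which determine the blind sites, and on the random choices of the algorithm. Fix a colour, and let $\sigma_1,\sigma_2,\ldots$ be the blind sites whose leaders receive it, in order of arrival. Any two of them are non-adjacent, so one is a rival of the other, and by blindness the rival comes later. Their levels are therefore strictly increasing. If $\ell \geq 2$ and $\sigma_{\ell+1}$ exists, then both $x(\sigma_1)$ and $x(\sigma_\ell)$ lie in $\sigma_\ell \cap \sigma_{\ell+1}$. These are distinct pairs, so $x(\sigma_\ell) = x(\sigma_1)$.

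Now let $\sigma$ be a blind site. The graph seen when its leader arrives is determined by the marks of the sites that appeared before $\sigma$. The same is then true of the event $\sigma_\ell = \sigma$ and, on this event, of $x(\sigma_1)$. Since $x(\sigma)$ is independent of those marks, summing over $\sigma$ gives
\[
\Prob(\sigma_{\ell+1} \text{ exists}) \leq \tfrac12 \, \Prob(\sigma_\ell \text{ exists}) \qquad \text{for } \ell \geq 2.
\]
The expected number of blind sites whose leaders have our colour is thus at most three times the probability that the colour is used.

Summing over the colours and removing the conditioning, we see that the expected number of colours used is at least $kL/18$. For some choice of the marks, the algorithm therefore uses at least $\chi L/18 = \Omega(\chi \log n)$ colours in expectation.
\end{proof}

For systems, we can arrange that a colour is of little use even within a single level. We combine a covering version of the example in~\cite{BIK} with an error-correcting code that ties the levels together. The use of such a code, to make many early decisions determine a few later ones, comes from the lower bound for prophet inequalities of Rubinstein and Singla~\cite{RS}, which was sharpened by Zhang~\cite{Zha}.

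Let $n$ be large and let $L$ be the largest power of $2$ with $L^{9L} \leq n$, so that $n < (2L)^{18L}$ and $L = \Theta(\log n/\log\log n)$. Set
\[
D = L^2, \qquad Q = L^{3L} \qquad \text{and} \qquad \mu = Q/D^L = L^L.
\]
Let $\Field$ be the field of order $Q$, and fix $A \subseteq \Field$ with $|A| = L$. Fix also a map $h = (h_a)_{a \in A} : \Field \to [D]^A$ that takes each value exactly $\mu$ times. For $i \in [L]$, choose $B_i \subseteq \Field$ of size $m_i = L^{2(L-i)+1}$, and call the pairs $(i,b)$ with $b \in B_i$ the \emph{blocks} of level $i$.

A \emph{word} assigns a triple $(y_\beta,s_\beta,z_\beta) \in \Field^3$ to each block $\beta$, subject to the following condition for every level $i$. If $e_1,\ldots,e_{N_i}$ are the entries of the triples at the levels above $i$, listed in a fixed order, then there is a constant $g_i \in \Field$ such that
\begin{equation} \label{eqn:code}
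y_{(i,b)} = g_i + \sum_{\ell=1}^{N_i} e_\ell \, b^\ell \qquad \text{for all } b \in B_i.
\end{equation}
Note that $N_i = 3\sum_{j > i} m_j < m_i/L$. Words can be built from level $L$ down to level $1$, with a free choice of each $g_i$, $s_\beta$ and $z_\beta$.

The sites in a block $\beta$ are the quadruples $(\beta,y,a,u)$ with $y,u \in \Field$ and $a \in A$. They have the same level as $\beta$, and their marks are uniform in $[D]$. The number of vertices required is $\sum_i 2^{L-i} m_i L Q^2 \leq L^{9L}$. The $LQ$ sites with given $\beta$ and $y$ form the \emph{plane} $(\beta,y)$. For $s,z \in \Field$, the \emph{line} $(s,z)$ of this plane consists of the $L$ sites with $u = sa + z$, and it \emph{captures} such a site if the mark of the site is $h_a(s)$. A word captures, in each block $\beta$, the sites captured by the line $(s_\beta,z_\beta)$ of the plane $(\beta,y_\beta)$.

We declare a set of vertices to be independent if some word captures all of their sites. Each site is captured by some line, and hence by some word, so this defines a system. Whether a set is independent depends only on its own sites and their marks. We first check that the system has a good colouring.

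\begin{lemma} \label{lem:offline}
With probability at least $1 - \frac1n$ over the marks, $\chi \leq 12 Q^2 \log L$.
\end{lemma}

\begin{proof}
Call a line \emph{full} if it captures all of its sites. Given the mark of a site, exactly $Q/D$ lines capture it, and no two of them share another site. The number of full lines through the site therefore has distribution $\Bin(Q/D, D^{1-L})$, with mean $\mu$. Let $\Good$ be the event that this number lies between $\mu/2$ and $2\mu$ for every site. Then $\Prob(\Good^c) \leq 2ne^{-\mu/8} \leq \frac1n$, and we assume from now on that $\Good$ holds.

Each plane has at most $2\mu Q$ full lines, since every line meets the $Q$ sites with a given value of $a$. Choose each full line independently with probability $(2\log L)/\mu$. In expectation at most $4Q\log L$ lines are chosen, and at most $LQe^{-\log L} = Q$ sites of the plane lie on none of them. Adding a line to capture each of these sites, we see that every plane has a set of at most $N = \lceil 5Q\log L \rceil$ lines that together capture all of its sites.

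We now build $2QN$ words at once, from level $L$ downwards. At level $i$, choose their constants $g_i$ independently and uniformly. For each of the at most $Q^2$ planes $(\beta,y)$ of this level, the number of words with $y_\beta = y$ has distribution $\Bin(2QN,1/Q)$. Since $Q^2 e^{-N/4} < 1$, we may fix the constants so that every plane receives at least $N$ words. We then share out the lines found above among those words. The finished words capture every site, so $\chi \leq 2QN \leq 12Q^2\log L$.
\end{proof}

An on-line algorithm does much worse, because it must commit itself to a line before it has seen the marks on it.

\begin{lemma} \label{lem:online}
When the marks are random, every on-line algorithm uses at least $L^2Q^2/25$ colours in expectation.
\end{lemma}

\begin{proof}
Call a leader of level $i$ \emph{punctual} if its arrival time lies in $(2^{i-L-1},2^{i-L}]$, which happens with probability $e^{-1/2} - e^{-1} > \frac15$. The punctual leaders arrive in order of level. Give each punctual leader of level $i$ weight $1/m_i$. As this level has $m_iLQ^2$ sites, the expected total weight is at least $L^2Q^2/5$.

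Condition on the arrival times and on the random choices of the algorithm, and fix a colour. It suffices to show that the expected weight given this colour is at most five times the probability that the colour is used.

Say that a block is \emph{settled} once it has the same triple in all words that capture the sites of the punctual leaders given our colour so far. No block is settled before the colour has been used. Two such leaders in the same block settle it, since they determine a plane and a line. Such leaders in $m_i/L$ different blocks of level $i$ determine the polynomial in~\eqref{eqn:code}, and so they settle every block of every higher level.

Consider first the punctual leaders that receive our colour while their blocks are unsettled. There are at most two in each block. Let $i^*$ be the first level $i$, if there is one, in which at least $m_i/L$ blocks contain punctual leaders of our colour. Then the leaders under consideration have weight at most $2/L$ in each level before $i^*$ (or in every level, if there is no such $i^*$), at most $2$ in level $i^*$, and $0$ in later levels. Their total weight is at most $4$.

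Now consider a block at the moment when it becomes settled. A later leader in this block can receive our colour only if its site is one of $L$ known sites and has one known mark. The marks of the sites that have not yet appeared are independent of the past, so the conditional expectation of the number of such leaders is at most $L/D = 1/L$. Summing over the blocks, their expected weight is at most
\[
\sum_{i=1}^{L} m_i \cdot \frac{1}{m_i} \cdot \frac1L = 1
\]
times the probability that the colour is used, as required.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:systems}]
At most $n$ colours are ever used, so the marks for which the bound in Lemma~\ref{lem:offline} fails contribute at most $1$ to the expectation in Lemma~\ref{lem:online}. There is thus a choice of marks for which $\chi \leq 12Q^2\log L$ and the algorithm uses at least $L^2Q^2/25 - 1$ colours in expectation. Its competitive ratio is therefore
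\[
\Omega\left( \frac{L^2}{\log L} \right) = \Omega\left( \frac{\log^2 n}{(\log\log n)^3} \right). \qedhere
\]
\end{proof}

\end{document}
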